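\documentclass[]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{lem}{Lemma}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Maximal Gaussian Mass and Lattice Theta Functions]{Maximal Gaussian Mass of Stable Lattices up to Dimension 64 and Estimates for Lattice Theta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
	Regev \& Stephens-Davidowitz conjectured that $\Z^n$ has the largest Gaussian mass, at every scale, among all lattices without a sublattice of determinant less than 1. We prove this for $n \leq 64$ and determine the case of equality. It was previously known for $n \leq 4$ and, for integral unimodular lattices, for $n \leq 32$. Along the way we show that the refined log-convexity of $\theta_3$, due to Faulhuber \& Steinerberger, holds for the theta function of every lattice in every dimension.
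\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction.} Minkowski's theorem says that a lattice of small determinant has many short vectors. The converse fails, because the short vectors may all lie in a dense sublattice of lower rank. Dadush conjectured that this is essentially the only obstruction, and his conjecture became the reverse Minkowski theorem of Regev \& Stephens-Davidowitz \cite{RS24}. A convenient way of counting the short vectors of a lattice $L \subset \R^n$ of rank $n$ is its theta function, or Gaussian mass,
$$
	\Theta_L(t) = \sum_{x \in L} e^{-\pi t |x|^2}, \qquad t > 0.
$$
The determinant of a sublattice is its covolume in its own linear span. We call $L$ \emph{weakly stable} if
$$
	\det L' \geq 1 \qquad \mbox{for every nonzero sublattice}~L' \subset L,
$$
and \emph{stable} if in addition $\det L = 1$. Integral lattices, those in which all inner products are integers, are weakly stable. Every lattice is built from rescaled stable lattices by means of its canonical filtration \cite{Gra84, Stu76}, so that a bound for stable lattices gives a bound for all lattices. The basic example is $\Z^n$, for which $\Theta_{\Z^n} = \theta_3^n$. Here and below
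$$
	\theta_3(t) = \sum_{j \in \Z} e^{-\pi t j^2} \qquad \mbox{and} \qquad \theta_4(t) = \sum_{j \in \Z} (-1)^j e^{-\pi t j^2}.
$$

The reverse Minkowski theorem states that $\Theta_L(t) \leq 3/2$ for weakly stable $L$ once $t \geq C \log^2 (2n)$. The correct order $t \geq C \log (2n)$ is now known, see Letwin, Reis \& Rothvoss \cite{LRR} for this and for applications to covering radii and flatness constants. These results compare $L$ with $\Z^n$ up to a change of scale. Whether $\Z^n$ is exactly the worst case is a more delicate matter.

\section{Statement of results}

\subsection{Main result.} The following question was raised in \cite{RS24}. It was restated for integral lattices in \cite{RSint} and, in connection with wiretap coding, for unimodular lattices by Bollauf \& Lin \cite{BL}.

\begin{conj}[Regev \& Stephens-Davidowitz]
	If $L$ is weakly stable of rank $n$, then $\Theta_L(t) \leq \theta_3(t)^n$ for all $t > 0$.
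\end{conj}

Regev \& Stephens-Davidowitz \cite{RS24} proved the inequality for $t \geq (n+2)/(2\pi)$ and for $t \leq 2\pi/(n+2)$, which covers every $t$ only when $n \leq 4$. Together with Eisenberg \cite{ERS} they proved its analogue for the Epstein zeta function. Further progress has concerned special classes. Kominers \cite{Kom1, Kom2} treated integral unimodular lattices of rank at most 32, even unimodular lattices of rank 40, and the lattices obtained from binary self-dual codes. Shi, Dai \& Sol\'e \cite{SDS} treated extremal unimodular lattices. We make no arithmetic assumption.

\begin{theorem}[Main result]\label{main}
	Let $L$ be a weakly stable lattice of rank $n \leq 64$. Then
	$$
		\Theta_L(t) \leq \theta_3(t)^n \qquad \mbox{for all}~t > 0.
	$$
	If equality holds for one value of $t$, then $L$ is isometric to $\Z^n$.
\end{theorem}

In particular, the conjectures of \cite{RSint} and \cite{BL} on the Gaussian mass of integral and unimodular lattices hold up to rank 64. By Bernstein's theorem, $\Z^n$ also maximizes $\sum_{x \neq 0} f(|x|^2)$ in these dimensions for every completely monotone $f$. We do not prove the conjecture for $n \geq 65$.

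We use the compactness argument and the induction on the rank of \cite{RS24}, which go back to Shapira \& Weiss \cite{SW}. In \cite{RS24} the sharp inequality is obtained by showing that $L \mapsto \Theta_L(t)$ has no local maxima. This route is closed to us, since local maxima exist in dimension 32 \cite{HMTVZ}. We will instead maximize in $L$ and $t$ simultaneously and study logarithmic derivatives.

\subsection{Refined logarithmic convexity.} In their work on Gabor frame bounds, Faulhuber \& Steinerberger \cite{FS} proved that
\begin{equation}\label{eq_FS}
	t \frac{\theta_3'(t)}{\theta_3(t)} \quad \mbox{is strictly increasing} \qquad \mbox{and} \qquad t \frac{\theta_4'(t)}{\theta_4(t)} \quad \mbox{is strictly decreasing on}~(0,\infty).
\end{equation}
Their idea of treating theta functions as convex or concave functions of $\log t$, in combination with the symmetry $t \mapsto 1/t$, underlies this paper. We will need both halves of \eqref{eq_FS}, and we will need the first half for arbitrary lattices.

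\begin{theorem}[Refined logarithmic convexity for lattices]\label{convex}
	For every lattice $L$ of any rank $n \geq 1$,
	$$
		t \frac{\Theta_L'(t)}{\Theta_L(t)} \qquad \mbox{is strictly increasing on}~(0,\infty).
	$$
	Consequently, $\Theta_L(rs)\Theta_L(r/s) \geq \Theta_L(r)^2$ for all $r,s > 0$, with equality only for $s = 1$.
\end{theorem}

We have not found this statement in the literature. The proof in \cite{FS} relies on the first terms of the series being dominant for $t \geq 1$, which is false in high dimensions. We use the Gaussian Poincar\'e inequality instead. This tool is also behind the (B)-theorem of Cordero-Erausquin, Fradelizi \& Maurey \cite{CFM} on dilates of convex sets, and our integrations by parts are of the kind used for R\'enyi entropies along the heat flow (see e.g.\ \cite{WY}).

\subsection{The shortest vector of a maximizer.} A stable lattice of rank $n \geq 2$ is \emph{strictly stable} if all its sublattices of rank $1, \dots, n-1$ have determinant larger than 1. We call $(L,t)$ an \emph{interior maximizer} if $L$ is strictly stable and the quotient $\Theta_L(t)/\theta_3(t)^n$ attains there its maximum over all stable lattices of rank $n$ and all $t>0$. Since $\Z^n$ is a competitor, we then have $\Theta_L(t) \geq \theta_3(t)^n$. Theorem \ref{main} amounts to saying that interior maximizers do not exist. We will show this by bounding
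$$
	m = \min\left\{ |x|^2 : x \in L,~x \neq 0 \right\} > 1
$$
from both sides in terms of the functions
$$
	g(t) = \log \theta_3(t) \qquad \mbox{and} \qquad \sigma(t) = -2t\frac{\theta_3'(t)}{\theta_3(t)}.
$$

\begin{theorem}[The shortest vector is short]\label{upper}
	Let $(L,t)$ be an interior maximizer of rank $n$, let $a \leq t \leq b$ and suppose that $\ell = g(a) - \frac{1}{2}\sigma(a)\log(b/a)$ is positive. Then
	$$
		m \leq \frac{n \sigma(t)}{2\pi b \, (1 - e^{-n\ell})}.
	$$
\end{theorem}

This is a consequence of Theorem \ref{convex}. For the opposite direction we introduce
$$
	W(t) = \log\big(t(1-\sigma(t))\big), \qquad \Psi(t) = \log(1-\sigma(t)) - 2g(t), \qquad \sigma_\eps(t) = \frac{2}{\eps}\left(g(te^{-\eps}) - g(t)\right).
$$
The functions $W$ and $\Psi$ are increasing. The number $\sigma_\eps(t)$ is the logarithmic average of $\sigma$ over $[te^{-\eps},t]$ and decreases with $t$.

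\begin{theorem}[The shortest vector is long]\label{lower}
	Suppose that the conjecture holds in all ranks below $n$, and let $(L,t)$ be an interior maximizer of rank $n$. Define $t' > t$ by $W(t') = W(t) + \log m$ and assume that $t' \leq 4$. Then
	$$
		\frac{\Psi(t') - \Psi(t)}{W(t') - W(t)} \leq \sigma_\eps(t) \qquad \mbox{for}~\eps = \eps_0 := \frac{1}{2}\log\frac{4}{3}.
	$$
	If $m \geq 2.95$, the same holds for $\eps = \eps_1 := 0.082$.
\end{theorem}

The proof estimates, in two ways, the Gaussian mass of the dual vectors orthogonal to a shortest vector. The concavity of $\log \theta_4$ in $\log t$ makes $\Psi$ a concave function of $W$, so the left-hand side is large unless $m$ is. For $t=1$ and $n = 64$, for example, Theorem \ref{upper} gives $m \leq 4.64$ while Theorem \ref{lower} gives $m > 4.64$.

\subsection{Open problems.} The conjecture remains open for $n \geq 65$. More careful numerical work would probably gain a few dimensions, but not many. At $t=1$, Theorem \ref{lower} cannot exclude any $m > 4\theta_3(1)^4 = 5.57\ldots$, whereas the bound of Theorem \ref{upper} grows linearly in $n$. What seems to be missing is a version of Theorem \ref{convex} that improves when neither $L$ nor its dual has short vectors. One may also ask for a directional version of Theorem \ref{convex}: is the covariance matrix of the discrete Gaussian, multiplied by $t$, decreasing in the order of positive semidefinite matrices? We prove this only for its trace.

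\section{Preliminary reductions}

\subsection{Explicit formulae.} We write $\E_{L,t}$ for the expectation with respect to the probability weights $e^{-\pi t|x|^2}/\Theta_L(t)$ on $L$, and $\mu_k(t) = \E_{\Z,t}\, j^k$. Setting $\delta(t) = -t\sigma'(t)$, we have
\begin{equation}\label{eq_moments}
	\sigma = 2\pi t \mu_2 \qquad \mbox{and} \qquad \delta = 2\pi^2t^2(\mu_4 - \mu_2^2) - \sigma.
\end{equation}
By \eqref{eq_FS}, $\sigma$ is decreasing. Jacobi's identity $g(1/t) = g(t) + \frac12 \log t$ and its derivative $\sigma(t) + \sigma(1/t) = 1$ show that $0 < \sigma < 1$, that $\sigma(1) = 1/2$, and that
\begin{equation}\label{eq_dual}
	e^{W(t)} = 2\pi \mu_2(1/t), \qquad \Psi(t) = W(t) - 2g(1/t).
\end{equation}

\begin{lemma}\label{lem_concave}
	The function $\phi = \delta + \sigma(1-\sigma)$ satisfies
	$$
		\phi(t) = \frac{\pi^2}{4} \, \theta_4(t)^4 \, \theta_4(1/t)^4 \leq \phi(1) < 1.1974.
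	$$
	Moreover, $\Psi$ is a concave function of $W$ in the range $t \geq 1$.
\end{lemma}

\begin{proof}
	By \eqref{eq_moments}, $\phi = 2\pi^2t^2(\mu_4 - 3\mu_2^2)$. We use the classical identities \cite[Chapter 21]{WW}
	$$
		\vartheta_3(2z)\vartheta_3(0)^3 = \vartheta_3(z)^4 + \vartheta_1(z)^4 \qquad \mbox{and} \qquad \vartheta_1'(0) = \theta_2\theta_3\theta_4
	$$
	for the nome $e^{-\pi t}$. For $f(z) = \vartheta_3(z)/\vartheta_3(0) = \E_{\Z,t}\, e^{2ijz}$ they give
	$$
		\log f(2z) - 4 \log f(z) = \theta_2^4\theta_4^4 z^4 + O(z^6).
	$$
	Comparing coefficients, $8(\mu_4 - 3\mu_2^2) = \theta_2^4\theta_4^4$, and the formula for $\phi$ follows from $\sqrt{t}\,\theta_2(t) = \theta_4(1/t)$. By the second half of \eqref{eq_FS}, $\phi$ is decreasing for $t \geq 1$. Also $\phi(t) = \phi(1/t)$ and $\phi(1) = 1.19731\ldots$. Finally,
	\begin{equation}\label{eq_derivatives}
		tW' = 1 + \frac{\delta}{1-\sigma}, \qquad t\Psi' = \sigma + \frac{\delta}{1-\sigma}, \qquad \mbox{so that} \qquad \frac{d\Psi}{dW} = \frac{\phi}{\phi + (1-\sigma)^2}.
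	\end{equation}
	The last expression is decreasing for $t \geq 1$, because $\phi$ decreases and $1-\sigma$ increases.
\end{proof}

\subsection{Reduction to interior maximizers.} For a primitive sublattice $N \subset L$, let $L/N$ be the projection of $L$ onto $N^\perp$, and let $L^*$ be the dual lattice. The following facts are standard, see \cite{Gra84} and \cite[Section 2]{RS24}.
\begin{itemize}
	\item The stable lattices of rank $n$ form a compact set. The strictly stable ones form an open subset of the lattices of determinant 1. Both classes are closed under duality.
	\item If $N \subset L$ is primitive and $\det L = 1$, then $\det(L^* \cap N^\perp) = \det N$. If $L$ is stable and $\det N = 1$, then $N$ and $L/N$ are stable.
	\item Every lattice $N$ has a filtration $\{0\} = N_0 \subset \dots \subset N_k = N$ by primitive sublattices such that $N_i/N_{i-1}$ is $e^{\lambda_i/2}$ times a stable lattice, with $\lambda_1 < \dots < \lambda_k$.
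\end{itemize}
Poisson summation shows that a translate $N+z$, with $z \notin N$ in the span of $N$, has smaller Gaussian mass than $N$. Hence
\begin{equation}\label{eq_split}
	\Theta_L(t) \leq \Theta_N(t)\,\Theta_{L/N}(t),
\end{equation}
with equality only if $L$ is the orthogonal sum of $N$ and $L/N$. Let $r_i$ be the rank of $N_i/N_{i-1}$ in the filtration above. If the conjecture holds for stable lattices of ranks $r_1, \dots, r_k$, we obtain
\begin{equation}\label{eq_HN}
	\log \Theta_N(t) \leq \sum_{i=1}^k r_i \, g(te^{\lambda_i}), \qquad \mbox{where} \quad \sum_{i=1}^k r_i\lambda_i = 2\log\det N.
\end{equation}
If $N$ is weakly stable, all $\lambda_i$ are nonnegative, and one of them is positive unless $N$ is stable. As $g$ is strictly decreasing, it suffices to prove Theorem \ref{main} for stable lattices. The case $n=1$ is trivial.

\begin{lemma}\label{lem_reduction}
	Let $n \geq 2$ and suppose that Theorem \ref{main} holds in all ranks below $n$. If there is no interior maximizer $(L,t)$ of rank $n$ with $t \geq 1$, then it holds in rank $n$.
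\end{lemma}

\begin{proof}
	By Poisson summation, $\Theta_L(t)/\theta_3(t)^n$ is invariant under $(L,t) \mapsto (L^*,1/t)$, so there are no interior maximizers at all. For stable $L$ and $t \geq 1$ we have $\Theta_L(t) - 1 \leq e^{-\pi(t-1)}\Theta_L(1)$. The quotient therefore tends to 1 uniformly in $L$ as $t \to \infty$ or $t \to 0$. Since it equals 1 for $\Z^n$, it attains its supremum. At any maximum $(L,t)$, the lattice $L$ has a proper primitive sublattice $N \neq \{0\}$ of determinant 1. By \eqref{eq_split} and the hypothesis, the maximum is 1 and $L$ is isometric to $\Z^n$.
\end{proof}

As in \cite{LRR, RS24}, optimality with respect to the metric gives information about moments.

\begin{lemma}\label{lem_optimality}
	If $(L,t)$ is an interior maximizer and $e$ is a unit vector, then
	$$
		\E_{L,t}\langle x,e\rangle^2 = \mu_2(t) \qquad \mbox{and} \qquad \E_{L,t}\langle x,e\rangle^4 \leq \mu_2(t)^2 + \frac{\mu_2(t)}{\pi t} + \frac{\mu_4(t)}{n}.
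	$$
\end{lemma}

\begin{proof}
	Stretch $L$ in the direction $e$ by the factor $\sqrt{1+\beta}$. For small $\beta$, the result is $(1+\beta)^{1/(2n)}$ times a stable lattice. Thus
	$$
		\beta \mapsto \log \sum_{x \in L} e^{-\pi t(|x|^2 + \beta\langle x,e\rangle^2)} - n\, g\big(t(1+\beta)^{1/n}\big)
	$$
	has a local maximum at $\beta = 0$. The first derivative there is $-\pi t\, \E_{L,t}\langle x,e\rangle^2 + \sigma/2$. The second derivative is $\pi^2t^2\Var_{L,t}(\langle x,e\rangle^2) - \sigma/2 - \delta/(2n)$. Both claims now follow from \eqref{eq_moments}.
\end{proof}

\subsection{A useful lemma.} We will need a sharp lower bound for the probability that an integer random variable of given variance vanishes.

\begin{lemma}\label{lem_useful}
	Let $(p_j)_{j \in \Z}$ be a symmetric probability distribution such that $p_0 > 0$ and $p_j \geq p_0 (p_1/p_0)^{j^2}$ for all $j$. If $\sum j^2p_j = \mu_2(r)$ for some $r \geq 1/4$, then $p_0 \geq 1/\theta_3(r)$.
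\end{lemma}

\begin{proof}
	Put $q = p_1/p_0$, $Q = e^{-\pi r} < 1/2$ and $v = \mu_2(r) < 1/(2\pi r) < 1$. Write $p_j/p_0 = q^{j^2} + e_j$, where $e_j \geq 0$ and $e_j = 0$ for $|j| \leq 1$. The two distributions have the same variance $v$, so
	$$
		\sum_{|j| \geq 2}(j^2 - v)e_j = \sum_{j \neq 0}(j^2 - v)\big(Q^{j^2} - q^{j^2}\big).
	$$
	The left-hand side is nonnegative, which forces $q \leq Q$. The function $x \mapsto \sum_{j \geq 1}(j^2-4)x^{j^2}$ has derivative $-3 + 45x^8 + 192x^{15} + \dots < 0$ on $[0,1/2]$. We may therefore replace $j^2$ by 4 in the factor $j^2 - v$ on both sides, and get
	$$
		(4-v)\sum_{j} e_j \leq (4-v)\sum_{j}\big(Q^{j^2} - q^{j^2}\big).
	$$
	This says that $1/p_0 \leq \theta_3(r)$.
\end{proof}

\section{Proof of Theorem \ref{convex}}

Fix $t > 0$ and let $\xi$ be a random point of $\Gamma = \sqrt{2\pi t}\,L$ with weights proportional to $e^{-|\xi|^2/2}$. Then
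$$
	t\frac{d}{dt}\left(t\frac{\Theta_L'(t)}{\Theta_L(t)}\right) = \frac14 \Var|\xi|^2 - \frac12 \E|\xi|^2,
$$
so our goal is the inequality $\Var|\xi|^2 > 2\,\E|\xi|^2$. We move to the torus $\R^n/\Lambda$ with $\Lambda = 2\pi\Gamma^*$. By Poisson summation there is a constant $c>0$ such that
$$
	p(y) := \sum_{\lambda \in \Lambda} e^{-|y-\lambda|^2} = c\sum_{\xi \in \Gamma} e^{-|\xi|^2/4}e^{i\langle \xi,y\rangle}.
$$
Let $\langle h \rangle = \int hp^2 / \int p^2$ denote the mean of a function on the torus with respect to the weight $p^2$, and put
$$
	s = \nabla \log p, \qquad S = \nabla^2\log p, \qquad V = \frac{\Delta p}{p} = \operatorname{tr} S + |s|^2.
$$
Parseval's identity gives
\begin{equation}\label{eq_parseval}
	\E|\xi|^2 = \langle |s|^2\rangle = -\langle V\rangle \qquad \mbox{and} \qquad \Var|\xi|^2 = \langle V^2\rangle - \langle V\rangle^2.
\end{equation}
We abbreviate $A = \langle \|S\|^2\rangle$, with the Hilbert-Schmidt norm, and $B = \langle s^{T}Ss\rangle$. Three facts are needed.
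\begin{itemize}
	\item \textbf{Fact 1.} $4\Var|\xi|^2 \geq 3A + 2B$.
	\item \textbf{Fact 2.} $A \geq 4\langle|s|^2\rangle$.
	\item \textbf{Fact 3.} $B > -2\langle|s|^2\rangle$.
\end{itemize}
Together they give $4\Var|\xi|^2 > 8\langle|s|^2\rangle = 8\,\E|\xi|^2$, as required.

\begin{proof}[Proof of Fact 1]
	For smooth periodic $h$, integration by parts reads $\langle \partial_jh\rangle = -2\langle hs_j\rangle$. The function $D = \operatorname{tr} S + 2|s|^2$ therefore satisfies $\langle Dh\rangle = -\langle s\cdot\nabla h\rangle$. This gives $\langle D\rangle = 0$ and $\langle D|s|^2\rangle = -2B$. Since $\partial_i \operatorname{tr} S = \sum_j\partial_jS_{ij}$, it also gives
	$$
		\langle D\operatorname{tr}S\rangle = -\sum_{i,j}\langle s_i\,\partial_jS_{ij}\rangle = \sum_{i,j}\big\langle S_{ij}(S_{ij} + 2s_is_j)\big\rangle = A + 2B.
	$$
	Hence $\langle D^2\rangle = (A+2B) - 4B = A - 2B$. Now $2V = D + \operatorname{tr}S$, and by \eqref{eq_parseval}
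	$$
		4\Var|\xi|^2 = \langle D^2\rangle + 2\langle D\operatorname{tr}S\rangle + \big(\langle(\operatorname{tr}S)^2\rangle - \langle\operatorname{tr}S\rangle^2\big) \geq 3A + 2B. \qedhere
	$$
\end{proof}

\begin{proof}[Proof of Fact 2]
	We unfold one factor $p$ and use the parallelogram law, as in \cite{RS17}. For periodic $h$,
	$$
		\int_{\R^n/\Lambda} hp^2 = \int_{\R^n} h(y)p(y)e^{-|y|^2}dy = \sum_{\lambda \in \Lambda} e^{-|\lambda|^2/2}\int_{\R^n} h\Big(\frac{\lambda}{2} + w\Big)e^{-2|w|^2}dw.
	$$
	So the weight $p^2$ is a mixture of Gaussians of covariance $I/4$ centered at the points $\lambda/2$. As $p$ is even and periodic, it is symmetric about each of these points. Thus $w \mapsto s_i(\lambda/2 + w)$ is odd and has Gaussian mean zero. The Gaussian Poincar\'e inequality yields
	$$
		\int_{\R^n} s_i\Big(\frac{\lambda}{2} + w\Big)^2e^{-2|w|^2}dw \leq \frac14\int_{\R^n} \Big|\nabla s_i\Big(\frac{\lambda}{2} + w\Big)\Big|^2e^{-2|w|^2}dw.
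	$$
	It remains to sum over $i$ and, with the weights $e^{-|\lambda|^2/2}$, over $\lambda$.
\end{proof}

\begin{proof}[Proof of Fact 3]
	The matrix $S(y) + 2I$ is four times the covariance matrix of the distribution $e^{-|y-\lambda|^2}/p(y)$ on $\Lambda$, and is therefore positive definite. Since $p$ is not constant, $s$ does not vanish identically.
\end{proof}

We have shown that $\log\Theta_L$ is a strictly convex function of $\log t$. The second statement of Theorem \ref{convex} is the midpoint inequality for this function.

\section{Proof of Theorem \ref{upper}}

Summing Lemma \ref{lem_optimality} over an orthonormal basis gives $-2t\Theta_L'(t)/\Theta_L(t) = n\sigma(t)$. We carry this information from $t$ to $b \geq t$ with Theorem \ref{convex}. The monotonicity of the logarithmic derivative gives
$$
	\E_{L,b}|x|^2 = -\frac{\Theta_L'(b)}{\pi\Theta_L(b)} \leq \frac{n\sigma(t)}{2\pi b}.
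$$
A convex function lies above its tangents and $\Theta_L(t) \geq \theta_3(t)^n$, so
$$
	\log\Theta_L(b) \geq n\Big(g(t) - \frac{\sigma(t)}{2}\log\frac{b}{t}\Big) \geq n\ell.
$$
The last step holds because the expression in parentheses has derivative $-\frac12\sigma'(t)\log(b/t) \geq 0$ for $t \leq b$. Finally, every nonzero vector has squared length at least $m$, so that
$$
	m\,(1 - e^{-n\ell}) \leq m\Big(1 - \frac{1}{\Theta_L(b)}\Big) \leq \E_{L,b}|x|^2 \leq \frac{n\sigma(t)}{2\pi b}.
$$
This proves Theorem \ref{upper}. \qed

\section{Proof of Theorem \ref{lower}}

Let $v \in L$ satisfy $|v|^2 = m$. The lattice $N = L^* \cap v^\perp$ has rank $n-1$ and determinant $\sqrt{m}$, and it is weakly stable because $L^*$ is stable. Draw $\xi$ from $L^*$ with weights proportional to $e^{-\pi|\xi|^2/t}$, and let $p_j$ be the probability that the integer $\langle\xi,v\rangle$ equals $j$. We estimate
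$$
	p_0 = \frac{\Theta_N(1/t)}{\Theta_{L^*}(1/t)}
$$
from below and from above. Note that $(L^*,1/t)$ is again an interior maximizer.

\begin{lem}[Lower estimate]
	We have $\log p_0 \geq -g(1/t')$.
\end{lem}

\begin{proof}
	By Lemma \ref{lem_optimality} and \eqref{eq_dual}, $\sum j^2p_j = m\,\mu_2(1/t) = \mu_2(1/t')$. Write $\rho(X) = \sum_{\xi \in X}e^{-\pi|\xi|^2/t}$. The inequality of Regev \& Stephens-Davidowitz \cite{RS17} states that
	$$
		\rho(N+x)^2\rho(N+y)^2 \leq \rho(N)^2\rho(N+x+y)\rho(N+x-y)
	$$
	for all $x,y$ in the span of $N$. It extends to all $x,y \in \R^n$, because by the parallelogram law the components orthogonal to $N$ contribute the same factor to both sides. As $v$ is primitive, there is $\xi_1 \in L^*$ with $\langle\xi_1,v\rangle = 1$, and $p_j$ is proportional to $\rho(N + j\xi_1)$. Choosing $x = j\xi_1$ and $y = \xi_1$, we find
	$$
		\log p_{j+1} - 2\log p_j + \log p_{j-1} \geq 2\log(p_1/p_0).
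	$$
	Summing twice gives $p_j \geq p_0(p_1/p_0)^{j^2}$. Now apply Lemma \ref{lem_useful} with $r = 1/t'$.
\end{proof}

\begin{lem}[Upper estimate]
	For $\eps$ as in Theorem \ref{lower}, $\log p_0 \leq -g(1/t) - \frac12(1-\sigma_\eps(t))\log m$.
\end{lem}

\begin{proof}
	Consider the canonical filtration of $N$, for which $0 \leq \lambda_1 < \dots < \lambda_k$ and $\sum r_i\lambda_i = \log m$. We first show that $\lambda_k \leq \eps$. The sublattice $L' = L \cap N_{k-1}^\perp$ has rank $r = r_k + 1 \geq 2$ and the same determinant as $N_{k-1}$ (where $\det\{0\} = 1$). Hence
	$$
		(r-1)\lambda_k = \log m - 2\log\det L'.
	$$
	Stability gives $\det L' \geq 1$, and the definition of Hermite's constant $\gamma_r$ gives $(\det L')^2 \geq (m/\gamma_r)^r$. Using the first bound if $m \leq \gamma_r$ and the second one otherwise, we get
	\begin{equation}\label{eq_hermite}
		\lambda_k \leq \frac{\log\gamma_r}{r-1} - \max\Big(0,\ \log\frac{m}{\gamma_r}\Big).
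	\end{equation}
	By Mordell's inequality \cite{Mor44}, $(\log\gamma_r)/(r-1)$ is nonincreasing in $r$. Its value at $r=2$ is $\eps_0 < 0.1439$, so $\lambda_k \leq \eps_0$. Suppose next that $m \geq 2.95$. Blichfeldt's bound \cite{Bli14}
	$$
		\gamma_r \leq \frac{2}{\pi}\,\Gamma\Big(2 + \frac r2\Big)^{2/r}
	$$
	is increasing in $r$. It gives $\log\gamma_r < 1.018$ for $r \leq 13$ and $\log\gamma_{14} < 1.064$. So \eqref{eq_hermite} yields
	$$
		\lambda_k < 0.1439 - \log 2.95 + 1.018 < \eps_1 \quad \mbox{if}~r \leq 13, \qquad \lambda_k < \frac{1.064}{13} < \eps_1 \quad \mbox{if}~r \geq 14.
	$$

	We now apply \eqref{eq_HN} to $N$. By \eqref{eq_FS}, $\lambda \mapsto g(e^\lambda/t)$ is convex and thus lies below its chord on $[0,\eps]$. Together with Jacobi's identity, this gives
	$$
		\log\Theta_N(1/t) \leq (n-1)g(1/t) + \frac{g(e^\eps/t) - g(1/t)}{\eps}\log m = (n-1)g(1/t) - \frac{1-\sigma_\eps(t)}{2}\log m.
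	$$
	The claim follows from $\log\Theta_{L^*}(1/t) \geq n\,g(1/t)$.
\end{proof}

The two estimates show that $2g(1/t') - 2g(1/t) \geq (1-\sigma_\eps(t))\log m$. By \eqref{eq_dual},
$$
	\Psi(t') - \Psi(t) = \log m - 2g(1/t') + 2g(1/t) \leq \sigma_\eps(t)\log m,
$$
which is Theorem \ref{lower}. \qed

\section{Proof of Theorem \ref{main}}

We argue by induction on $n$. By Lemma \ref{lem_reduction}, it is enough to derive a contradiction from the existence of an interior maximizer $(L,t)$ with $2 \leq n \leq 64$ and $t \geq 1$. We distinguish three ranges of $t$. The only numerical input consists of values of $\theta_3$ and $\theta_3'$ at finitely many points $t \geq 1$. At these points the terms with $|j| \leq 2$ determine both series up to an error below $10^{-10}$. We will use the following rounded values.
$$
	\begin{array}{c|c|c|r|r}
		t & g(t) & \sigma(t) & W(t) & \Psi(t) \\ \hline
		1    & 0.08290 & 0.50000 & -0.69315 & -0.85895 \\
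		1.16 & 0.05096 & 0.36215 & -0.30123 & -0.55158 \\
		1.29 & 0.03416 & 0.27222 & -0.06312 & -0.38609 \\
		1.35 & 0.02838 & 0.23731 &  0.02920 & -0.32766 \\
		1.44 & 0.02146 & 0.19211 &  0.15131 & -0.25625 \\
		1.58 & 0.01388 & 0.13681 &  0.31030 & -0.17488 \\
		1.8  & 0.00698 & 0.07863 &  0.50590 & -0.09584 \\
		2.1  & 0.00272 & 0.03590 &  0.70538 & -0.04201 \\
		2.34 & 0.00128 & 0.01885 &  0.83112 & -0.02159 \\
		2.6  & 0.00057 & 0.00926 &  0.94621 & -0.01044
	\end{array}
$$
The bound in Theorem \ref{upper} increases with $n$, so we may always evaluate it at $n = 64$.

\subsection{The range $1 \leq t \leq 1.29$.} We apply Theorem \ref{upper} with $[a,b] = [1,1.16]$ and with $[a,b] = [1.16,1.29]$. In these two cases $\ell > 0.04579$ and $\ell > 0.0317$, respectively, and in both cases $b(1-e^{-64\ell}) > 1.098$. Therefore
\begin{equation}\label{eq_mbound}
	m \leq 9.28\,\sigma(t).
\end{equation}
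It follows that $e^{W(t')} = t(1-\sigma(t))m \leq 9.28\,t/4 < 3 < e^{W(4)}$, so Theorem \ref{lower} applies.

On $[1/1.29,\,1.29]$ we have $|1/2 - \sigma| < 0.228$. By Lemma \ref{lem_concave}, on this interval
$$
	\delta = \phi - \frac14 + \Big(\frac12 - \sigma\Big)^2 < 0.9474 + 0.228^2 < 1.
$$
This has two consequences for $1 \leq t \leq 1.29$. First,
\begin{equation}\label{eq_eta}
	\sigma_{\eps_0}(t) \leq \sigma(t) + 0.072 \qquad \mbox{and} \qquad \sigma_{\eps_1}(t) \leq \sigma(t) + 0.041.
\end{equation}
Second, $d = 1/2 - \sigma(t)$ satisfies $d \leq \log t$, and hence
\begin{equation}\label{eq_248}
	t\,\sigma(t)(1-\sigma(t)) \geq e^d\Big(\frac14 - d^2\Big) \geq 0.248.
\end{equation}
The last inequality only has to be checked at $d=0$ and $d = 0.228$, since the middle term is log-concave. The remaining dependence on $t$ is handled by the following lemma.

\begin{lemma}\label{lem_G}
	Let $\eta > 0$ and $\log C + 2\eta > 2.224$. Then
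	$$
		G_{C,\eta}(t) = -\Psi(t) - (\sigma(t) + \eta)\log(C\sigma(t)) \qquad \mbox{is increasing on}~[1,1.29].
	$$
\end{lemma}

\begin{proof}
	By \eqref{eq_moments} and $\mu_4 \geq \mu_2$, we have $\delta \geq \sigma(\pi t - 1 - \sigma/2)$, so $\sigma/\delta \leq 1/(\pi - 5/4) < 0.53$. Using \eqref{eq_derivatives} and $\sigma \leq 1/2$,
	$$
		\frac{t\,G_{C,\eta}'}{\delta} = 1 - \frac{\sigma}{\delta} + \frac{\eta}{\sigma} + \log(C\sigma) - \frac{1}{1-\sigma} \geq 0.47 + 2\eta + \log C + \Big(\log\sigma - \frac{1}{1-\sigma}\Big).
	$$
	The term in parentheses is concave in $\sigma$ and exceeds $-2.694$ at both ends of $[0.27,0.5]$.
\end{proof}

Suppose that $m \leq C\sigma(t)$, and that Theorem \ref{lower} holds with an $\eps$ for which $\sigma_\eps(t) \leq \sigma(t) + \eta$. Define $t'' \geq t'$ by $W(t'') = W(t) + \log(C\sigma(t))$. By Lemma \ref{lem_concave}, the chord of the curve $(W,\Psi)$ from $t$ to $t''$ is no steeper than the chord from $t$ to $t'$. Theorem \ref{lower} thus implies
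$$
	\Psi(t'') - \Psi(t) \leq (\sigma(t) + \eta)\log(C\sigma(t)).
$$
By \eqref{eq_248}, $W(t'') \geq \log(0.248\,C)$. Since $\Psi$ is increasing, we conclude that
\begin{equation}\label{eq_test}
	G_{C,\eta}(t) \leq -\Psi(T) \qquad \mbox{whenever} \quad W(T) \leq \log(0.248\,C).
\end{equation}
We may take $T = 2.1$ for $C = 8.2$ and $T = 2.34$ for $C = 9.28$. We now use \eqref{eq_test} three times, each time together with \eqref{eq_eta} and Lemma \ref{lem_G}.
\begin{itemize}
	\item If $1.16 \leq t \leq 1.29$, we use \eqref{eq_mbound} and $\eps = \eps_0$. This contradicts \eqref{eq_test}, because
	$$
		G_{9.28,\,0.072}(t) \geq G_{9.28,\,0.072}(1.16) > 0.025 > -\Psi(2.34).
	$$
	\item If $1 \leq t \leq 1.16$ and $m \leq 8.2\,\sigma(t)$, we again use $\eps = \eps_0$. This contradicts \eqref{eq_test}, because
	$$
		G_{8.2,\,0.072}(t) \geq G_{8.2,\,0.072}(1) > 0.051 > -\Psi(2.1).
	$$
	\item If $1 \leq t \leq 1.16$ and $m > 8.2\,\sigma(t)$, then $m > 8.2\,\sigma(1.16) > 2.95$. We can therefore use \eqref{eq_mbound} and $\eps = \eps_1$. This contradicts \eqref{eq_test}, because
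	$$
		G_{9.28,\,0.041}(t) \geq G_{9.28,\,0.041}(1) > 0.028 > -\Psi(2.34).
	$$
\end{itemize}

\subsection{The range $1.29 \leq t \leq 2.1$.} Let $t \geq 1.29$ and $q = e^{-\pi t}$. Then $\mu_2(t) \leq g(t) \leq 2q$. The second inequality is $\theta_3 \leq e^{2q}$. The first follows by comparing
$$
	g \geq \Big(1 - \frac{1}{\theta_3}\Big) + \frac12\Big(1 - \frac{1}{\theta_3}\Big)^2 \geq 1 - \frac{1}{\theta_3} + q^2 \qquad \mbox{with} \qquad \mu_2 \leq 1 - \frac{1}{\theta_3} + 7q^4.
$$
Theorem \ref{upper} with $a = b = t$ now gives
\begin{equation}\label{eq_y}
	m \leq \frac{y}{1 - e^{-y}}, \qquad \mbox{where} \quad y = n\,g(t).
\end{equation}
The right-hand side increases with $y$. Let $M(t)$ be its value for $n=64$, a decreasing function of $t$, and put
$$
	R(b) = \frac{\Psi(2.6) - \Psi(b)}{W(2.6) - W(b)}.
$$
We cover the range by five intervals $[a,b]$. For the last column below, note that $e^{-\eps_0} = \sqrt3/2$.
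$$
	\begin{array}{c|c|c|c}
		[a,b] & W(b) + \log M(a) & R(b) & \sigma_{\eps_0}(a) \\ \hline
		{[1.29,\,1.35]} & < 0.932 & > 0.345 & < 0.334 \\
		{[1.35,\,1.44]} & < 0.927 & > 0.308 & < 0.296 \\
		{[1.44,\,1.58]} & < 0.921 & > 0.258 & < 0.245 \\
		{[1.58,\,1.8]}  & < 0.919 & > 0.193 & < 0.181 \\
		{[1.8,\,2.1]}   & < 0.922 & > 0.130 & < 0.110
	\end{array}
$$
Let $t \in [a,b]$. The second column shows that $W(t') = W(t) + \log m < W(2.6)$, so $t' < 2.6$. The slope of a chord of a concave function decreases when either endpoint moves to the right. Hence
$$
	\frac{\Psi(t') - \Psi(t)}{W(t') - W(t)} \geq R(b) > \sigma_{\eps_0}(a) \geq \sigma_{\eps_0}(t),
$$
which contradicts Theorem \ref{lower}.

\subsection{The range $t \geq 2.1$.} Here $m$ is so close to 1 that a single pair of shortest vectors violates the second-order condition of Lemma \ref{lem_optimality}. We have $q < 0.00137$ and $y \leq 2nq < 0.176$, so that \eqref{eq_y} gives
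$$
	m - 1 \leq \frac y2 + \frac{y^2}{12} \leq 1.03\,nq.
$$
We also have $\mu_2 \leq \mu_4 \leq 2q$. As all nonzero vectors have length at least 1, Lemma \ref{lem_optimality} implies
$$
	\frac{1}{\Theta_L(t)} \geq 1 - \E_{L,t}|x|^2 = 1 - n\mu_2 \geq 1 - 2nq.
$$
Let $e$ be the direction of a shortest vector $v$. Keeping only the contributions of $\pm v$, we find
$$
	\E_{L,t}\langle x,e\rangle^4 \geq \frac{2m^2e^{-\pi tm}}{\Theta_L(t)} \geq 2q\,e^{-\pi t(m-1)}(1 - 2nq) \geq 2q\big(1 - nq(2 + 1.03\,\pi t)\big).
$$
On the other hand, Lemma \ref{lem_optimality} bounds the left-hand side by $2q\,\big(2q + 1/(\pi t) + 1/n\big)$. The functions $q(2 + 1.03\,\pi t)$ and $2q + 1/(\pi t)$ are decreasing in $t$. Evaluating them at $t = 2.1$, we arrive at
$$
	1 \leq 0.0121\,n + 0.155 + \frac1n.
$$
The right-hand side is convex in $n$ and smaller than $0.95$ for both $n = 2$ and $n = 64$. This contradiction completes the proof of Theorem \ref{main}. \qed

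\end{document}
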